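\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\R{{\bf R}}
\def\F{{\bf F}}

\title{Complex cobordism and Hedetniemi's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $X$ and $Y$ be finite complexes with free involutions.
  We show that the $\Z/2$-index of $X\times Y$ can be an arbitrarily
  small fraction of the indices of both factors.
  This disproves the topological Hedetniemi conjecture of Matsushita
  and Wrochna. The same happens for every non-trivial finite group.
  As a corollary, the Poljak--R\"odl function is sublinear:
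  the product of two $n$-chromatic graphs can have chromatic number $o(n)$.

  The factors are joins of lens spaces and of unitary groups.
  The main step is to bound the index of a product of long joins
  by the height of an Euler class in complex cobordism.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. By a free $G$-complex we mean a non-empty
finite free $G$-CW complex. Its index $\ind X$ is the least $d$ for which
there is a $G$-map from $X$ to the $(d+1)$-fold join $G^{*(d+1)}$.
For $G=\Z/2$ this join is the sphere $S^d$ with the antipodal action.
The two projections of a product give
\begin{equation}\label{index-product}
  \ind(X\times Y)\le\min(\ind X,\ind Y).
\end{equation}
There is a parallel inequality for the chromatic numbers of finite graphs,
\begin{equation}\label{chromatic-product}
  \chi(H\times H')\le\min(\chi(H),\chi(H')),
\end{equation}
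where two vertices of $H\times H'$ are adjacent if they are adjacent
in both coordinates.

Hedetniemi conjectured that \eqref{chromatic-product} is always an equality,
and Shitov~\cite{Shitov} disproved this. The extent of the failure is measured
by the Poljak--R\"odl function~\cite{PoljakRodl}
\[
  f(n)=\min\{\,\chi(H\times H'):\chi(H)\ge n,\ \chi(H')\ge n\,\}.
\]
The assertion that \eqref{index-product} is always an equality for $G=\Z/2$
is known as the topological Hedetniemi conjecture.
Matsushita~\cite{Matsushita} and Wrochna~\cite{Wrochna} showed that it would
follow from Hedetniemi's. It is the weaker of the two statements,
so counterexamples among graphs do not decide it.

We show that \eqref{index-product} can be off by any prescribed factor.

\begin{theorem}\label{main-result}
  Let $p$ be a prime dividing the order of $G$, and let $N\ge1$.
  For all sufficiently large $s$ there are free $G$-complexes $X$ and $Y$
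  with
  \[
    \min(\ind X,\ind Y)\ge2^{N+1}s-2
    \qquad\text{and}\qquad
    \ind(X\times Y)<12\,p(p+2)N^2s.
  \]
\end{theorem}

\begin{theorem}\label{sublinear}
  The Poljak--R\"odl function satisfies $\lim_{n\to\infty}f(n)/n=0$.
\end{theorem}

After Shitov's work, Tardif and Zhu~\cite{TardifZhu} proved that $n-f(n)$
is unbounded, and He and Wigderson~\cite{HeWigderson} that
$\limsup f(n)/n<1$. The best asymptotic bound we know of is
$\limsup f(n)/n\le1/2$, due to Zhu~\cite{Zhu}.
These results leave open whether $f$ grows linearly.
On the topological side, Bui and Daneshpajouh~\cite{BuiDaneshpajouh} showed
that \eqref{index-product} can be strict unless $G$ is a cyclic $p$-group
or a generalised quaternion group.
Theorem~\ref{main-result} includes these remaining groups.

The examples are explicit. Write $\mu_n\subset S^1$ for the group of
$n$-th roots of unity, and put $C=\mu_p$ and $M=p^N$.
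We identify $\mu_{pM}/\mu_M$ with $C$ by means of the $M$-th power map.
Scalar multiplication then gives free actions of $C$ on the lens space
and on the unitary group
\[
  A=S^{2(2p)^N-1}/\mu_M,\qquad U=U(M).
\]
For $G=C$ we shall take the $s$-fold joins $X=A^{*s}$ and $Y=U^{*s}$.
Given a free $C$-complex~$Z$, let $x\in MU^2(Z/C)$ be the Euler class
in complex cobordism of the line bundle associated with $C\subset S^1$.

\begin{proposition}\label{examples}
  These spaces have the following properties.
  \begin{enumerate}
  \item\label{part-unitary}
    $\ind U^{*s}\ge2Ms-1$ for all $s\ge1$.
  \item\label{part-lens}
    $\ind A^{*s}\ge2^{N+1}s-2$ for all $s\ge1$.
  \item\label{part-product}
    $x^{(p+1)N+1}=0$ in $MU^*((A\times U)/C)$.
    This remains true if the action on~$U$ is twisted
    by an automorphism of~$C$.
  \end{enumerate}
\end{proposition}

Our model for the cochains on $U$ follows Koszul duality in the form given by
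Franz~\cite{Franz}. For a group with exterior homology, he describes the
cochains on a pull back of the universal bundle by a Koszul complex,
with arbitrary coefficients. His method, which builds on an observation
of Stasheff, is to take one cocycle on the classifying space for each exterior
generator and to multiply the resulting maps by means of a diagonal.
We apply this method to the map $BC\to BU(M)$, where the cocycles are the
Chern classes $\binom Mi x^i$.
Modulo~$p$ all but the last one vanish, and this makes the index large.
In cobordism already the first one imposes the relation $Mx=0$,
which leads to part~\eqref{part-product}.
(The cohomology of $U/C$ itself is classical, see
Baum--Browder~\cite{BaumBrowder}.)

The vanishing of an Euler class in cobordism is only a necessary condition
for the existence of an equivariant map to a sphere.
After passing to long joins, it becomes sufficient up to a logarithmic factor.

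\begin{theorem}\label{joins}
  Let $Z_1$ and $Z_2$ be free $C$-complexes, and let $c$ and $k$ be
  positive integers such that
  \[
    x^c=0\ \text{ in }\ MU^*((Z_1\times Z_2)/C)
    \qquad\text{and}\qquad
    2^k\ge\dim Z_1+\dim Z_2+2.
  \]
  Then $\ind(Z_1^{*s}\times Z_2^{*s})<6kcs$ for all sufficiently large~$s$.
\end{theorem}

This rests on the nilpotence theorem of Devinatz, Hopkins and
Smith~\cite{DHS}, in the form of a vanishing curve for the Adams--Novikov
spectral sequence. Stolz~\cite{Stolz} and Meyer~\cite{Meyer} used stable
cohomotopy Euler classes and the classical Adams spectral sequence
to study the index of projective and lens spaces.
The $K$-theoretic argument for part~\eqref{part-lens} of
Proposition~\ref{examples} is also known, see Vick~\cite{Vick}.

\medbreak

Section~\ref{preliminaries} sets up notation and states the form of the
nilpotence theorem that we use.
Proposition~\ref{examples} is proved in Sections \ref{Koszul}
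and~\ref{lens}, and Theorem~\ref{joins} in Section~\ref{proof-joins}.
We deduce the first two theorems in Section~\ref{proof-main}
and compare them with known positive results in Section~\ref{other-indices}.
An appendix contains the passage from stable to actual sections
of a sphere bundle.

\section{Preliminaries}\label{preliminaries}

The prime $p$ is fixed, and $L$ denotes the standard one-dimensional complex
representation of $C=\mu_p$. We write $S(V)$ for the unit sphere of a
representation or vector bundle~$V$, and $S^V$ for the (fibrewise) one-point
compactification.

By obstruction theory, the join $G^{*(d+1)}$ in the definition of the index
may be replaced by any $d$-dimensional $(d-1)$-connected free $G$-complex.
In particular, a free $C$-complex~$Z$ satisfies $\ind Z\le2m-1$
if and only if there is a $C$-map $Z\to S(mL)$.

The unreduced suspension of a space~$Z$ is denoted by $\Sigma Z$.
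It is the cofibre of $Z_+\to S^0$, and $\Sigma\emptyset=S^0$.
For compact $C$-spaces there are equivariant homeomorphisms
\begin{equation}\label{join-formulas}
  \Sigma(Z*Z')\cong\Sigma Z\wedge\Sigma Z'
  \qquad\text{and}\qquad
  (Z*Z')_+/Z'_+\cong Z_+\wedge\Sigma Z'.
\end{equation}
The first one is compatible with the maps from~$S^0$.

A \emph{$C$-spectrum} is a spectrum with an action of~$C$ in the Borel sense,
that is, a functor from $BC$ to the $\infty$-category of spectra.
Smash products carry the diagonal action, and ordinary spectra the trivial one.
We write $F(-,-)$ for function spectra and $D=F(-,S^0)$ for duals.

Let $a\colon S^0\to S^L$ be the inclusion.
For a free $C$-complex~$Z$, the composition
$Z_+\to S^0\to S^{mL}$ is an element
\[
  a^m_Z\in\pi_0\,F(Z_+,S^{mL})^{hC}.
\]
This is the stable cohomotopy Euler class of the vector bundle
$Z\times_CmL$ over $Z/C$. The Thom isomorphism identifies
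$\pi_0\,F(Z_+,S^{mL}\wedge MU)^{hC}$ with $MU^{2m}(Z/C)$,
and the image of $a^m_Z$ with~$x^m$.

Let $I$ be the fibre of the unit $S^0\to MU$, and $I^j$ its $j$-th smash power.
An element of $\pi_*T$ has Adams--Novikov filtration at least~$j$
if it lifts to $\pi_*(I^j\wedge T)$.
The following consequence of the nilpotence theorem is due to Hopkins and Smith.

\begin{theorem}\label{vanishing-curve}
  There is a function $\phi\colon\N\to\N$ with $\phi(d)/d\to0$
  that has the following property.
  If $T$ is a connective $p$-local spectrum and $i\le d$,
  then every element of $\pi_iT$ of Adams--Novikov filtration
  at least $\phi(d)$ is zero.
\end{theorem}

See Mathew~\cite{Mathew} or \cite[App.~B]{BHS}.
The result is also phrased by saying that $\tau_{\le d}S^0_{(p)}$ has
$MU$-exponent $o(d)$, which means that $I^j\to S^0$ becomes null after smashing
with it for some $j=o(d)$. This implies the statement above because
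$\pi_iT=\pi_i(\tau_{\le d}S^0_{(p)}\wedge T)$ for $i\le d$.

\section{The Koszul complex of $U(M)$}\label{Koszul}

In this section we prove part~\eqref{part-unitary} of
Proposition~\ref{examples}. Cochains and cohomology have coefficients
in~$\F_p$, and $\bar x\in H^2(BC)$ is the first Chern class of~$L$.
We work in the derived category of $\F_p[C]$-modules,
where tensor products are taken over $\F_p$ with the diagonal action.

A class $\gamma\in H^j(BC)$ is a morphism $\F_p[-j]\to\F_p$.
Its cone $K(\gamma)$ comes with a map $\F_p\to K(\gamma)$,
which we call the unit.
For a $C$-space~$Z$, let $J(Z)=\tilde C^*(\Sigma Z)$ be the fibre
of the unit $\F_p\to C^*(Z)$.
Then $H^*(C;J(Z))$ is the cohomology of the pair $(BC,Z_{hC})$.

The Borel construction $U_{hC}$ is the pull back of the universal
$U(M)$-bundle along the map $BC\to BU(M)$ classifying the representation~$ML$.
The Chern classes of this representation are
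$\gamma_i=\binom Mi\bar x^i$.

\begin{lemma}\label{Koszul-model}
  There is a unit-preserving isomorphism
  \[
    K(\gamma_1)\otimes\cdots\otimes K(\gamma_M)\longrightarrow C^*(U).
  \]
\end{lemma}

\begin{proof}
  As $EU(M)$ is contractible, the $i$-th universal Chern class lifts to the pair
  $(BU(M),EU(M))$. Pulling back gives a morphism $\F_p[-2i]\to J(U)$
  that lifts~$\gamma_i$. On cones it induces a unit-preserving morphism
  $K(\gamma_i)\to C^*(U)$.
  Up to sign, this sends the generator of degree $2i-1$ in the cohomology
  of $K(\gamma_i)$ to the cohomology suspension $z_i\in H^{2i-1}(U)$
  of the Chern class.

  The diagonal of~$U$ is equivariant, so we can compose the tensor product of
  these morphisms with the cup product $C^*(U)^{\otimes M}\to C^*(U)$.
  The result is an isomorphism because $H^*(U)=\bigwedge(z_1,\dots,z_M)$.
\end{proof}

Since $M$ is a power of~$p$, we have $\gamma_i=0$ for $0<i<M$.
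For these~$i$ the unit of $K(\gamma_i)$ has a retraction.
Lemma~\ref{Koszul-model} therefore gives a unit-preserving morphism
$C^*(U)\to K(\bar x^M)$. Taking fibres of the units, we see that
$J(U)\to\F_p$ factors through $\bar x^M\colon\F_p[-2M]\to\F_p$.

By~\eqref{join-formulas}, the morphism $J(U^{*s})\to\F_p$ is the $s$-th tensor
power of $J(U)\to\F_p$. Hence it factors through $\bar x^{Ms}$.
The kernel of
\begin{equation}\label{characteristic-map}
  H^*(BC)\to H^*(U^{*s}/C)
\end{equation}
is the image of $H^*(C;J(U^{*s}))$, so it vanishes in degrees below $2Ms$.

If $d=\ind U^{*s}$, then $U^{*s}/C\to BC$ factors up to homotopy through a
complex of dimension~$d$. Thus \eqref{characteristic-map} annihilates
the non-zero group $H^{d+1}(BC)$, and we conclude that $d+1\ge2Ms$.

\section{The lens space and the end of the proof of
  Proposition~\ref{examples}}\label{lens}

Put $\Gamma=\mu_{pM}$ and $n=(2p)^N=2^NM$, and let $\lambda$ be the standard
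character of~$\Gamma$. Then $A=S(n\lambda)/\mu_M$,
and $L$ pulls back to $\lambda^M$ along $\Gamma\to C$.

Suppose that there is a $C$-map $A^{*s}\to S(mL)$.
Composing with the join of the quotient maps gives a $\Gamma$-map
\[
  S(sn\lambda)=S(n\lambda)^{*s}\to S(m\lambda^M).
\]
The $K$-theoretic Euler class $(1-\lambda^M)^m\in R(\Gamma)$ vanishes on
the target, hence on the source. By the Gysin sequence in equivariant
$K$-theory~\cite{Segal}, it is divisible by $(1-\lambda)^{sn}$.
Evaluate characters at a generator $\zeta$ of~$\Gamma$.
In $\Z[\zeta]$ the element $1-\zeta$ is prime,
and $1-\zeta^M$ is a unit times $(1-\zeta)^M$.
It follows that $Mm\ge sn$, that is, $m\ge2^Ns$.
So $\ind A^{*s}>2(2^Ns-1)-1$, which is part~\eqref{part-lens}.

\medbreak

For part~\eqref{part-product}, let $R$ be the even-degree part of the complex
cobordism ring of
\[
  (A\times U)/C=(S(n\lambda)\times U)/\Gamma.
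\]
Let $y_i\in R$ be the first Chern class of the line bundle associated
with $\lambda^{p^i}$, so that $y_N=x$. Writing $[p](t)$ for the $p$-series
of the universal formal group law, we have
\begin{equation}\label{relations}
  y_{i+1}=[p](y_i),\qquad [p](x)=0,\qquad y_0^n=0,\qquad Mx=0.
\end{equation}
The second relation holds because $\lambda^{pM}$ is trivial, and the third
because the bundle associated with $n\lambda$ has a nowhere vanishing section.
For the last one, note that the columns of a unitary matrix trivialise the
bundle associated with $ML$, whose first Chern class is~$Mx$.
If $C$ acts on~$U$ through $L^j$ with $j$ prime to~$p$,
the same argument gives $M\cdot[j](x)=0$.
Since $L$ is a power of $L^j$, the class $x$ is a multiple of $[j](x)$,
and again $Mx=0$.
All the $y_i$ are nilpotent, so substituting them into power series is harmless.

In characteristic~$p$, an endomorphism of a formal group law with vanishing
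linear term is a power series in~$t^p$, see \cite[App.~A2]{Ravenel}.
Hence there are $v\in MU^*$ and a power series~$h$ over $MU^*$ with
\[
  [p](t)\equiv vt^p+t^{2p}h(t)\pmod p.
\]
Put $u=v+x^ph(x)\in R$. The relation $[p](x)=0$ says that
\begin{equation}\label{xu}
  x^pu\in pR.
\end{equation}

We now compute in $R/(p,u)$, where $v$ is a multiple of~$x^p$.
For $i\le N$ the class $x$ is a multiple of~$y_i$,
so $v$ is a multiple of~$y_i^p$.
Therefore
\[
  y_{i+1}=vy_i^p+y_i^{2p}h(y_i)
\]
is a multiple of $y_i^{2p}$.
By induction, $x=y_N$ is a multiple of $y_0^{(2p)^N}=y_0^n=0$.

Back in~$R$, this means that $x\in(p,u)$.
Multiplying by $x^p$ and using~\eqref{xu}, we get $x^{p+1}\in pR$.
Consequently $x^{(p+1)N+1}$ is a multiple of $p^Nx=Mx=0$.
This completes the proof of Proposition~\ref{examples}.

\section{Proof of Theorem~\ref{joins}}\label{proof-joins}

A \emph{filtration of length~$l$} of a $C$-spectrum~$T$ is a sequence
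$0=T_0\to T_1\to\cdots\to T_l=T$. Its \emph{layers} are the cofibres
$T_i/T_{i-1}$. We say that $a^j$ \emph{annihilates}~$T$ if the map
of $C$-spectra $a^j\wedge1\colon T\to S^{jL}\wedge T$ is null.

\begin{lemma}\label{layers}
  Let $T$ and $T'$ have filtrations of lengths $l$ and~$l'$.
  \begin{enumerate}
  \item\label{layers-annihilate}
    If $a^c$ annihilates each layer of~$T$, then $a^{cl}$ annihilates~$T$.
  \item\label{layers-product}
    $T\wedge T'$ has a filtration of length $l+l'-1$ whose layers are finite
    wedges of smash products of a layer of~$T$ and a layer of~$T'$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  As $a^c$ annihilates $T/T_{l-1}$, the map $T\to S^{cL}\wedge T$
  lifts to $S^{cL}\wedge T_{l-1}$.
  By induction, the latter is annihilated by $a^{c(l-1)}$.
  This gives the first claim.

  For the second one, use the product filtration. Its $q$-th term is the
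  homotopy colimit of the $T_i\wedge T'_j$ with $i+j\le q+1$,
  and its $q$-th layer is the wedge of the
  $(T_i/T_{i-1})\wedge(T'_j/T'_{j-1})$ with $i+j=q+1$.
\end{proof}

What matters below is that lengths add under smash products.
Let $Z_1$, $Z_2$, $c$ and~$k$ be as in Theorem~\ref{joins}, and set
\[
  Z=Z_1^{*s}\times Z_2^{*s},\qquad m=3cs,\qquad T=F(Z_+,S^{mL})^{hC}.
\]
The spectrum $T$ is finite, with one cell of dimension $2m-i$ for each $i$-cell
of~$Z/C$. Because $Z/C$ is finite, we have
\begin{equation}\label{coefficients}
  T\wedge E\simeq\bigl(S^{mL}\wedge D(Z_+)\wedge E\bigr)^{hC}
\end{equation}
for any spectrum~$E$ with trivial action.

\begin{lemma}\label{high-filtration}
  For every $s\ge1$, the class $a^m_Z\in\pi_0T$ has Adams--Novikov filtration
  at least~$s$.
\end{lemma}

\begin{proof}
  Consider the ring $C$-spectrum
  \[
    P=D(Z_{1+})\wedge D(Z_{2+})\wedge MU=F((Z_1\times Z_2)_+,MU).
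  \]
  The hypothesis $x^c=0$ says that the map $S^0\to S^{cL}\wedge P$ given by
  $a^c$ and the unit is null. Multiplication by this element is the map
  $a^c\wedge1\colon P\to S^{cL}\wedge P$.
  Hence $a^c$ annihilates~$P$, and also $P\wedge E$ for any $C$-spectrum~$E$.

  Filter $Z_1^{*s}$ by the subspaces $Z_1^{*i}$ and dualise.
  By~\eqref{join-formulas}, this gives a filtration of $D((Z_1^{*s})_+)$
  of length~$s$ in which each layer has $D(Z_{1+})$ as a smash factor.
  The same applies to~$Z_2$.
  The cofibre $S^0/I^s$ of $I^s\to S^0$ has a filtration of length~$s$
  with layers $MU\wedge I^j$, $0\le j<s$.

  By Lemma~\ref{layers}\,\eqref{layers-product}, the smash product of these
  three objects, which is $D(Z_+)\wedge S^0/I^s$, has a filtration of length
  $3s-2$ with layers of the form $P\wedge E$.
  By Lemma~\ref{layers}\,\eqref{layers-annihilate}, it is annihilated by~$a^m$.
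  In particular, the composition
  \[
    S^0\longrightarrow D(Z_+)\wedge S^0/I^s
    \xrightarrow{\ a^m\wedge1\ }S^{mL}\wedge D(Z_+)\wedge S^0/I^s
  \]
  is null. In view of~\eqref{coefficients}, this means that $a^m_Z$ maps to zero
  in $\pi_0(T\wedge S^0/I^s)$. So it lifts to $\pi_0(T\wedge I^s)$.
\end{proof}

\begin{lemma}\label{stable-vanishing}
  If $s$ is sufficiently large, then $a^m_Z=0$.
\end{lemma}

\begin{proof}
  Put $d=2^ks$. Then
  \begin{equation}\label{dimension}
    \dim Z\le(\dim Z_1+\dim Z_2+2)\,s\le d,
  \end{equation}
  so $S^d\wedge T$ is connective. We regard $a_Z^m$ as an element
  of its $d$-th homotopy group.
  As $k$ does not depend on~$s$, we have $\phi(d)\le s$ for large~$s$.
  Theorem~\ref{vanishing-curve} and Lemma~\ref{high-filtration} then show
  that $a^m_Z$ vanishes after localising at~$p$.

  After inverting~$p$, the homotopy groups of the homotopy fixed points
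  are the $C$-invariants in those of the underlying spectrum.
  Non-equivariantly, the inclusion $S^0\to S^{2m}$ is null.
  Thus $a^m_Z$ also vanishes after inverting~$p$, and so it is zero.
\end{proof}

The dimension of $Z$ is in general far outside the stable range for the sphere
$S(mL)$. We bridge this gap with the following result,
whose proof is given in the appendix.

\begin{proposition}\label{destabilise}
  Let $\xi$ be a real vector bundle of rank $r\ge3$ over a finite complex~$B$,
  and assume that its stable cohomotopy Euler class vanishes.
  If $k\ge1$ and $2^{k-1}(r-2)\ge\dim B$,
  then the sphere bundle $S(k\xi)$ has a section.
\end{proposition}

Take $B=Z/C$ and $\xi=Z\times_CmL$, which has rank $r=2m$.
By~\eqref{dimension},
\[
  2^{k-1}(r-2)=2^k(3cs-1)\ge2^ks\ge\dim B.
\]
For large~$s$ we therefore get a section of $S(k\xi)$,
which is the same as a $C$-map $Z\to S(kmL)$.
Hence $\ind Z\le2km-1<6kcs$, and Theorem~\ref{joins} is proved.

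\section{Proof of Theorem~\ref{main-result} and of
  Theorem~\ref{sublinear}}\label{proof-main}

We start with the case $G=C$. Put $X=A^{*s}$ and $Y=U^{*s}$.
By Proposition~\ref{examples}, both have index at least $2^{N+1}s-2$.
Moreover,
\[
  \dim A+\dim U+2=2(2p)^N+M^2+1\le4p^{2N}\le2^{2pN},
\]
where the last step uses $p\le2^{p-1}$.
So Theorem~\ref{joins} applies with $k=2pN$ and $c=(p+2)N$. It gives
\begin{equation}\label{upper-bound}
  \ind(X\times Y)<12\,p(p+2)N^2s
\end{equation}
for large~$s$. The same bound holds if $Y$ is twisted by any of the finitely
many automorphisms of~$C$.

For general~$G$, choose an embedding $C\subset G$.
The join $G^{*(d+1)}$ is a $d$-dimensional $(d-1)$-connected free $C$-complex.
Hence the index of an induced $G$-complex $G\times_CZ$ equals that of the
$C$-complex~$Z$. In particular, $X'=G\times_CX$ and $Y'=G\times_CY$
satisfy the required lower bound, and
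\[
  X'\times Y'\cong G\times_C(X\times Y')
\]
has the same index as the $C$-complex $X\times Y'$.
As a $C$-space, $Y'$ is a disjoint union indexed by the double cosets of~$C$.
Each summand is either a twist of~$Y$ by an automorphism of~$C$,
or it admits a $C$-map to~$C$.
The product of~$X$ with a summand satisfies~\eqref{upper-bound} in the first
case and has index~$0$ in the second.
The index of a disjoint union is the maximum of the indices of the summands,
so Theorem~\ref{main-result} follows.

\medbreak

We now turn to graphs. The next lemma is essentially due to
Matsushita~\cite{Matsushita} and Wrochna~\cite{Wrochna}.
We include a direct proof using Borsuk graphs.

\begin{lemma}\label{graphs}
  For free $\Z/2$-complexes $X$ and~$Y$ there are finite graphs $H$ and~$H'$
  with
  \[
    \chi(H)\ge\ind X+2,\qquad\chi(H')\ge\ind Y+2,\qquad
    \chi(H\times H')\le\ind(X\times Y)+2.
  \]
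\end{lemma}

\begin{proof}
  Write the involutions as $z\mapsto-z$. Choose invariant metrics on $X$
  and~$Y$, and give $X\times Y$ the maximum metric.

  Let $d=\ind(X\times Y)$. The radial projections of the facets of an inscribed
  regular simplex cover $S^d$ by $d+2$ closed sets without antipodal pairs.
  Pulling them back gives a closed cover $F_1,\dots,F_{d+2}$ of $X\times Y$
  with $F_i\cap-F_i=\emptyset$. By compactness there is a $\delta>0$ such that
  $\dist(F_i,-F_i)\ge\delta$ for all~$i$, and such that $\dist(z,-z)\ge\delta$
  for all points $z$ of $X$ and of~$Y$.

  As vertices of~$H$ take a finite subset of~$X$ such that the open balls
  of radius $\delta/2$ around its points cover~$X$.
  Join $z$ and~$z'$ by an edge if $\dist(z,-z')<\delta$.
  Define $H'$ from~$Y$ in the same way. These graphs have no loops.
  Two adjacent vertices $w$, $w'$ of $H\times H'$ satisfy
  $\dist(w,-w')<\delta$, so they do not lie in a common~$F_i$.
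  Hence $\chi(H\times H')\le d+2$.

  Now take a proper colouring of~$H$ with $q$ colours, and let $O_i$ be the union
  of the open $\delta/2$-balls around the vertices of colour~$i$.
  If both $z$ and~$-z$ were in~$O_i$, two vertices of colour~$i$ would be
  adjacent. So $O_i\cap-O_i=\emptyset$.
  Let $(\psi_i)$ be a partition of unity subordinate to the cover $(O_i)$.
  The equivariant map
  \[
    X\to\R^{q-1},\qquad z\mapsto\bigl(\psi_i(z)-\psi_i(-z)\bigr)_{1\le i<q}
  \]
  has no zero. Indeed, at a zero we would have $\psi_i(z)=\psi_i(-z)=0$
  for all $i<q$, which puts both $z$ and~$-z$ into~$O_q$.
  Thus $\ind X\le q-2$. The same argument applies to~$H'$.
\end{proof}

Fix $N$. Theorem~\ref{main-result} for $G=\Z/2$ and Lemma~\ref{graphs} give
\[
  f(2^{N+1}s)\le96N^2s+1
\]
for all large~$s$. Since $f$ is non-decreasing, it follows that
\[
  \limsup_{n\to\infty}\frac{f(n)}n\le\frac{48N^2}{2^N}.
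\]
Letting $N$ tend to infinity proves Theorem~\ref{sublinear}.

\section{Relation to other indices}\label{other-indices}

Let $p=2$. The cohomological index of~$Z$ is the largest~$d$ such that the
generator $w$ of $H^1(BC;\F_2)$ satisfies $w^d\ne0$ in $H^*(Z/C;\F_2)$.
It is a lower bound for $\ind Z$, and for this invariant the analogue
of~\eqref{index-product} is an equality, see
Daneshpajouh--Karasev--Volovikov~\cite{DKV}.
A counterexample therefore needs a factor whose index is not detected by
ordinary cohomology. The lens space plays this role:
we have $w^2=0$ on $A/C$, and the index of $A^{*s}$ is detected by $K$-theory.
For the unitary group the situation is reversed.
Ordinary cohomology detects its index, while the relation $M(1-L)=0$
forces $(1-L)^{N+1}=0$ in $K(U/C)$.
Proposition~\ref{examples}\,\eqref{part-product} shows that on the product
the Euler class has small height in every complex oriented theory.

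Our argument gives no explicit rate in Theorem~\ref{sublinear},
because the required size of~$s$ depends on the function $\phi$
of Theorem~\ref{vanishing-curve}. It also does not decide
whether the Poljak--R\"odl function is bounded.

\section*{Appendix: From stable sections to sections}

We regard fibrations over~$B$ as functors from~$B$ to spaces,
and perform all constructions fibrewise.

Write $Q=\Omega^\infty\Sigma^\infty$. For an unpointed space~$F$,
let $Q'F$ be the homotopy fibre of $Q(F_+)\to Q(S^0)$ over the identity
of the sphere spectrum. There is a natural map $F\to Q'F$.
A choice of base point splits $\Sigma^\infty F_+$ as
$\Sigma^\infty F\vee S^0$, and identifies this map with the stabilisation
$F\to QF$. If $F$ is $t$-connected with $t\ge1$, then by Freudenthal's theorem
the latter is bijective on $\pi_i$ for $i\le2t$ and surjective for $i=2t+1$.
In this case the homotopy fibres of $F\to Q'F$ are $2t$-connected.

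\begin{proof}[Proof of Proposition~\ref{destabilise}]
  The Euler class is the second map in the cofibre sequence
  \[
    \Sigma^\infty S(\xi)_+\longrightarrow S^0\longrightarrow S^\xi
  \]
  of spectra over~$B$. As it is null, the first map has a right inverse.
  In other words, $Q'S(\xi)\to B$ has a section.

  For each $j\ge1$ we construct a fibration $E_j\to B$ with
  $2^{j-1}(r-2)$-connected fibres, together with a map $E_j\to S(j\xi)$
  over~$B$. We begin with $E_1=S(\xi)$.

  Given $E_j$, form the fibrewise join $E'=E_j*S(\xi)$.
  It maps to $S(j\xi)*S(\xi)=S((j+1)\xi)$,
  and its fibres are at least as highly connected as those of~$E_j$.
  The inclusion $S(\xi)\to E'$ carries the section of $Q'S(\xi)$
  to a section of~$Q'E'$.
  Let $E_{j+1}$ be the homotopy pull back of $E'\to Q'E'$ along this section.
  It maps to~$E'$, hence to $S((j+1)\xi)$.
  By the remarks above, its fibres are $2^j(r-2)$-connected.

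  The fibres of $E_k$ are $(\dim B)$-connected by hypothesis.
  So $E_k\to B$ has a section, and its image is a section of~$S(k\xi)$.
\end{proof}

\end{document}
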